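\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[british]{babel}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{hyp}{Hypothesis $\mathscr{H}_{\Theta}$}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}

\title{Prescribing the Zeros of Functions in the Selberg Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a multiset lying in a closed substrip of the critical strip consists of zeros of some function in the Selberg class if and only if it has $O(\log T)$ points with $T\le|\Im s|\le T+1$. In particular, a function in the class can vanish along an infinite vertical arithmetic progression, so that Putnam's theorem does not extend to the class, and a primitive function can have many zeros $\frac12+i\gamma$ of multiplicity $\gg\log\gamma$. For each $a\ne0$ we also find a function in the class that takes the value $a$ at $\gg T\log T$ points of the critical line up to height $T$. If the Riemann zeta function has a zero-free half-plane $\Re s>\Theta$ with $\Theta<1$, then any sequence of ordinates of bounded density can be prescribed while all the nontrivial zeros are kept on the critical line.
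\end{abstract}

\maketitle

\section{Introduction}

The positive ordinates of the zeros of the Riemann zeta function are expected to satisfy no linear relation over the rationals. One of the few results in this direction is due to Putnam~\cite{Putnam}, who proved in 1954 that they contain no infinite progression $u,2u,3u,\dots$. Lapidus and van Frankenhuijsen~\cite[Ch.~11]{LvF} found another proof and took up the question for other Dirichlet series. Quantitative versions were given by Martin and Ng~\cite{MN}, and by Li and Radziwi\l\l~\cite{LR}, who showed that $\zeta(s)$ is nonzero at one third or more of the points of any progression on the critical line. It is natural to ask whether Putnam's theorem holds throughout the Selberg class and, more generally, which configurations of zeros the axioms of that class forbid. We shall see that, in a closed substrip of the critical strip, they forbid only those with too many points.

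The Selberg class $\cS$ (see~\cite{Selberg}, \cite{Perelli}) consists of the Dirichlet series $F(s)=\sum a(n)n^{-s}$ with the following properties. First, $a(n)\ll_\epsilon n^\epsilon$. Second, $(s-1)^mF(s)$ is entire of finite order for some integer $m\ge0$. Third, some function $\Phi(s)=Q^s\prod_{j}\Gamma(\lambda_js+\mu_j)F(s)$, with finitely many factors, $Q,\lambda_j>0$ and $\Re\mu_j\ge0$, satisfies $\Phi=\omega\Phi^*$ with $|\omega|=1$. Here and below
\[
f^*(s)=\overline{f(1-\bar s)}.
\]
Fourth, $\log F(s)$ is a Dirichlet series supported on the prime powers, with coefficients $O(n^\theta)$ for some $\theta<\frac12$.

Our examples are of a more special kind. For positive integers $d$ and $q$ put
\be\label{H}
H(s)=q^{s/2}\pi^{-ds/2}\,\Gamma(s/2)^d,
\ee
and let $\cS(d,q)$ be the set of Euler products
\be\label{Euler}
F(s)=\prod_p\Big(1-\frac{a(p)}{p^s}\Big)^{-1},\qquad |a(p)|\le1,
\ee
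for which $\Phi=HF$ is entire of finite order and $\Phi=\Phi^*$. These belong to $\cS$, and have degree $d$ and conductor $q$.

We say that a function \emph{vanishes on} a multiset $\cZ$ if it vanishes at each point of $\cZ$ to at least the multiplicity of that point. We write $n_\cZ(k)$ for the number of $\rho\in\cZ$ with $k\le\Im\rho<k+1$, counted with multiplicity. Our main result is the following.

\begin{theorem}\label{thm 1}
Let $\frac12\le b<1$, and let $\cZ$ be a multiset in the strip $1-b\le\Re s\le b$. Some function in $\cS$ vanishes on $\cZ$ if and only if there is a constant $A\ge1$ such that
\be\label{density}
n_\cZ(k)\le A\log(|k|+3)\qquad(k\in\mathbb Z).
\ee
If \eqref{density} holds and $\epsilon>0$, then for all $d\ge d_0(A,b,\epsilon)$ and $q\ge q_0(A,b,\epsilon,d)$ the function may be taken in $\cS(d,q)$, with an Euler product that converges absolutely for $\Re s\ge b+\epsilon$.
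\end{theorem}

This answers the question about progressions. It also bears on the conjecture that almost all zeros of a primitive function are simple, which is predicted by the pair correlation conjecture for $\cS$ (see~\cite{MP}, \cite{Perelli}). Recall that $F\ne1$ is \emph{primitive} if it is not a product of two elements of $\cS$ different from $1$.

\begin{theorem}\label{thm 2}
\emph{(i)} For any real $u>0$ and $v$ there is an $F\in\cS$ such that
\[
F\big(\tfrac12+i(un+v)\big)=0\quad\text{for all } n\in\mathbb Z.
\]
\emph{(ii)} There are a primitive $F\in\cS$ and a constant $\kappa>0$ such that, for arbitrarily large $T$, at least $\kappa T$ distinct zeros $\frac12+i\gamma$ of $F$ with $0<\gamma\le T$ have multiplicity at least $\kappa\log T$.
\end{theorem}

Since $F$ has $O(T\log T)$ zeros up to height $T$, part (ii) disproves that conjecture. It also shows that the classical bound $O(\log\gamma)$ for the multiplicity cannot be improved in $\cS$.

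We next consider the roots of $F(s)=a$ with $a\ne0$. Selberg~\cite{Selberg} conjectured that only finitely many of them lie on the critical line. For the zeta function this is open; Lester~\cite{Lester} proved that at most half of them do. In $\cS$ the number of such roots can be of the same order as the number of zeros.

\begin{theorem}\label{thm 3}
Let $a\ne0$ be complex. For all $d\ge d_0(a)$ and $q\ge q_0(a,d)$ there is an $F\in\cS(d,q)$ such that
\[
\#\big\{0<t\le T: F(\tfrac12+it)=a\big\}\ge(1+o(1))\,T\log T .
\]
\end{theorem}

Theorem~\ref{thm 1} allows us to place zeros off the critical line, so one might hope to recover Putnam's theorem by adding the Riemann hypothesis to the axioms. To show that this does not help, we use the following statement about $\zeta(s)$, in which $\frac12\le\Theta<1$.

\begin{hyp}
\emph{The Riemann zeta function has no zeros with $\Re s>\Theta$.}
\end{hyp}

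Hypothesis $\mathscr H_{1/2}$ is the Riemann hypothesis, and $\mathscr H_{7/8}$ is a theorem of the recent preprint~\cite{OpenAI}. The three preceding theorems do not depend on it.

\begin{theorem}\label{thm 4}
Assume Hypothesis $\mathscr H_\Theta$ for some $\Theta<1$. Let $\cZ$ be a multiset on the critical line with $n_\cZ(k)\le A$ for all $k$. Then for all $d\ge d_0(A,\Theta)$ and $q\ge q_0(A,\Theta,d)$ there is an $F\in\cS(d,q)$ that vanishes on $\cZ$ and has all its nontrivial zeros on the critical line.
\end{theorem}

Our functions satisfy $\sum_p|a(p)|/p<\infty$. They are therefore quite unlike automorphic $L$-functions and do not obey Selberg's orthonormality conjecture. The theorems say nothing against the conjectures above in the automorphic case.

Zeros have been prescribed before for Euler products with no functional equation. Seip~\cite{Seip}, and then Bochkov and Romanov~\cite{BR}, did this for Helson zeta functions by approximating a Mellin integral with a sum over primes in short intervals, and Lemma~\ref{lem primes} is a variant of their idea. In the other direction, Hecke~\cite{Hecke} found functional equations with infinite-dimensional spaces of solutions when no Euler product is required. The Fourier interpolation formulae of Kulikov, Nazarov and Sodin~\cite{KNS} exhibit a related flexibility. Here we need the Euler product, the functional equation and the zeros at once. We seek $F$ in the form $V+\chi V^*$, where $\chi$ is the factor in the functional equation and $V$ vanishes on $\cZ$. When $d$ and $q$ are large, $\chi$ is so small to the right of the critical line that the requirement that $F$ be an Euler product can be met by the contraction principle. Functions of this shape, with $V$ a finite Euler product, were studied by Gonek~\cite{Gonek}, and our location of the zeros in Theorem~\ref{thm 4} is the classical Hermite--Biehler argument.

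We write $s=\sigma+it$ and $\tau=|t|+3$. A function is called \emph{regular} on a closed strip if it is continuous there and holomorphic in the interior. The symbol $\int_{(c)}$ denotes the integral upwards along the line of real part $c$.

\section{Proof of Theorem~\ref{thm 1}}

The necessity of \eqref{density} is classical. By the Riemann--von Mangoldt formula for $\cS$ (see~\cite{Selberg}, \cite{Perelli}), any $F\in\cS$ has $O(\log(|k|+3))$ zeros with $0<\sigma<1$ and $k\le t<k+1$.

For the converse, put
\[
\chi(s)=\frac{H(1-s)}{H(s)}=\frac{H^*(s)}{H(s)} .
\]
This function is holomorphic and nonzero for $0<\sigma<1$. We shall deduce the theorem from the next proposition.

\begin{prop}\label{prop}
Let $\frac12\le b<c<c'<1$, $A\ge1$ and $w\in\mathbb C$. Suppose that $d$ is large in terms of these five numbers, and that $q$ is large in terms of them and $d$. Then for every multiset $\cZ$ in $1-b\le\sigma\le b$ satisfying \eqref{density} there are an $F\in\cS(d,q)$ and a function $V$, holomorphic for $1-c'<\sigma<c'$, such that $V-w$ vanishes on $\cZ$ and
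\be\label{shape}
F=V+\chi V^*\qquad(1-c'<\sigma<c').
\ee
The Euler product of $F$ converges absolutely for $\sigma\ge c'$.
\end{prop}

Indeed, take $w=0$ and $c'\le b+\epsilon$, and apply the proposition to the union of $\cZ$ and its reflection in the critical line. This multiset satisfies \eqref{density} with $2A$ in place of $A$. Both $V$ and $V^*$ then vanish on $\cZ$, and hence so does $F$.

It remains to prove the proposition. We set $c_1=(c+c')/2$. By Stirling's formula,
\[
|\chi(s)|\le C^d\,(q\tau^d)^{1/2-c}\qquad(c\le\sigma\le c'),
\]
where $C$ depends only on $c$ and $c'$. Thus, given $L,\eta>0$, we have
\be\label{chi small}
|\chi(s)|\le\eta\,\tau^{-L}\qquad(c\le\sigma\le c')
\ee
as soon as $d\ge L/(c-\frac12)$ and $q$ is large in terms of $d,\eta,c,c'$.

Our first lemma says that \eqref{shape} need only be checked in a narrow strip.

\begin{lem}\label{lem reflect}
Let $F$ be an Euler product \eqref{Euler} that converges absolutely for $\sigma\ge c_1$. Let $V$ be holomorphic and bounded by a power of $\tau$ for $1-c'<\sigma<c'$. If $F=V+\chi V^*$ for $c_1<\sigma<c'$, then $F\in\cS(d,q)$ and \eqref{shape} holds.
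\end{lem}

\begin{proof}
Define $\Phi$ to be $HF$ for $\sigma>c_1$, to be $HV+(HV)^*$ for $1-c'<\sigma<c'$, and to be $(HF)^*$ for $\sigma<1-c_1$. The definitions agree where they overlap, so $\Phi$ is entire, and clearly $\Phi=\Phi^*$. Since $F$ is bounded for $\sigma\ge c_1$, Stirling's formula shows that $\Phi$ has finite order.
\end{proof}

We next construct a multiplier that vanishes on $\cZ$ and is close to $1$ when $\sigma\ge c$. It will be an infinite product of the following type.

\begin{lem}\label{lem product}
Let $0<b'<c<1$, $A,C,N\ge1$ and $0<\eta<1$. There are numbers $K\ge2$ and $M\ge1$, depending only on these, with the following property. Suppose that the real sequence $(t_j)$ has at most $A$ terms in each interval $[k,k+1)$, and that $\phi_j$ is holomorphic for $0<\sigma<1$, with
\be\label{phi bound}
|\phi_j(s)|\le(|t_j|+3)^{\,C-\frac12(t-t_j)^2-K(\sigma-b')}.
\ee
Then $B=\prod_j(1-\phi_j)$ converges absolutely and locally uniformly for $0<\sigma<1$, and
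\be\label{B bounds}
|B(s)-1|\le\eta\,\tau^{-N}\quad(c\le\sigma<1),\qquad |B(s)|\le\tau^M\quad(0<\sigma<1).
\ee
\end{lem}

\begin{proof}
Write $D_j=|t_j|+3$ and $u_j=|t-t_j|$, so that $\tau\le D_j(1+u_j)$. Suppose that $K'=K(c-b')-C-N$ is positive. For $\sigma\ge c$ we have
\[
\sum_j|\phi_j(s)|\le3^{-K'}\tau^{-N}\sum_j(1+u_j)^Ne^{-u_j^2/2}\ll_{A,N}3^{-K'}\tau^{-N}.
\]
We fix $K$ so large that the left-hand side is at most $\frac12\eta\tau^{-N}$. This gives the first bound in \eqref{B bounds}.

Now let $0<\sigma<1$ and put $E=C+K$. The exponent in \eqref{phi bound} is at most $E-\frac12u_j^2$. If $u_j>2\sqrt E$, then $|\phi_j(s)|\le e^{-u_j^2/4}$. This proves the convergence, and shows that these factors contribute $O_A(1)$. There are at most $A(4\sqrt E+2)$ other factors, each of modulus at most $2(\tau+2\sqrt E)^E$. As $\tau\ge3$, the second bound follows.
\end{proof}

\begin{lem}\label{lem multiplier}
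Let $\frac12\le b<c<1$, $A,N\ge1$ and $0<\eta<1$. There is an $M\ge1$, depending only on these, such that for every multiset $\cZ$ in $1-b\le\sigma\le b$ satisfying \eqref{density}, some function $B$ holomorphic for $0<\sigma<1$ vanishes on $\cZ$ and satisfies \eqref{B bounds}.
\end{lem}

\begin{proof}
Let $b'=(b+c)/2$ and $\Delta=b'-b$, and let $K>0$ be a parameter. Fix an integer $k$ and put $D=|k|+3$. Let $\omega$ be the monic polynomial whose roots are the $\rho\in\cZ$ with $k\le\Im\rho<k+1$. Its degree $m$ is at most $A\log D$. Define
\[
h_k(s)=D^{(s-ik)^2-K(s-b')},\qquad\text{so that}\qquad |h_k(s)|=D^{\sigma^2-(t-k)^2-K(\sigma-b')}.
\]
Let $\mathscr C$ be the positively oriented boundary of the rectangle $0\le\Re z\le b'$, $|\Im z-k|\le2$. The roots of $\omega$ lie inside $\mathscr C$, at distance at least $\Delta$ from it. By Hermite's interpolation formula, the polynomial
\[
P_k(s)=\frac1{2\pi i}\int_{\mathscr C}\frac{\omega(z)-\omega(s)}{z-s}\,\frac{dz}{\omega(z)h_k(z)}
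\]
agrees with $1/h_k$ at the roots of $\omega$, with multiplicity. So if $\phi_k=h_kP_k$, then $1-\phi_k$ vanishes on these roots.

On $\mathscr C$ we have $|h_k(z)|\ge D^{-4}$, whatever the value of $K$, and $|\omega(z)|\ge\Delta^m$. Let $0<\sigma<1$ and $u=|t-k|$. Each root $\rho$ satisfies $|z-\rho|\le4$ and $|s-\rho|\le u+2$, so
\[
\Big|\frac{\omega(z)-\omega(s)}{z-s}\Big|\le m(u+4)^{m-1}\le(2u+8)^m.
\]
The length of $\mathscr C$ is at most $10$. It follows that
\[
|\phi_k(s)|\le D^{\,6+A\log((2u+8)/\Delta)-u^2-K(\sigma-b')}.
\]
This implies \eqref{phi bound} with $t_k=k$ and with a constant $C$ that depends only on $A$ and $\Delta$. Since $C$ is independent of $K$, we may now take $K$ from Lemma~\ref{lem product}, and $B=\prod_k(1-\phi_k)$ is the required function.
\end{proof}

We turn to the arithmetic part of the argument. Let $\cB$ be the Banach space of functions $G$ that are regular on $c\le\sigma\le c'$ and have
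\[
\|G\|=\sup_{c\le\sigma\le c'}\tau^2|G(s)|<\infty .
\]
To $G\in\cB$ we attach
\[
g(x)=\frac1{2\pi i}\int_{(c)}G(z)x^{z-1}\,dz\qquad(x>0).
\]
The line of integration may be moved to $\Re z=c'$. From this and Mellin inversion we obtain
\be\label{g}
|g(x)|\le\|G\|\min(x^{c-1},x^{c'-1}),\qquad G(s)=\int_0^\infty g(x)x^{-s}\,dx\quad(c<\sigma<c').
\ee
The next lemma shows that each small $G$ differs from an Euler product by a function that continues across the critical line.

\begin{lem}\label{lem primes}
There are $r,C_0\ge1$ and $0<\epsilon_0\le1$, depending only on $c$ and $c'$, with the following property. To each $G\in\cB$ with $\|G\|\le\epsilon_0$ one can attach an Euler product $F_G$ of the form \eqref{Euler}, absolutely convergent for $\sigma\ge c_1$, such that $R_G=F_G-G$ extends from $c_1\le\sigma\le c'$ to a regular function on $1-c'\le\sigma\le c'$. Moreover $R_0=1$, and on this strip
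\be\label{R Lip}
|R_{G_1}(s)-R_{G_2}(s)|\le C_0\,\tau^r\|G_1-G_2\|.
\ee
\end{lem}

\begin{proof}
All constants in this proof depend only on $c$ and $c'$. Fix an integer $r\ge3$ with $1-1/r>c'$. Let $I_k=(k^r,(k+1)^r]$, and divide $I_k$ into $2r$ consecutive intervals $J_1,\dots,J_{2r}$ of equal length. Ingham~\cite{Ingham} proved that $(x,x+y]$ contains $(1+o(1))y/\log x$ primes when $x^{5/8+\epsilon}\le y\le x$. Hence each $J_i$ contains $\gg k^{r-1}/\log k$ primes when $k$ is large. We fix $k_0$ so that, for $k\ge k_0$, each $J_i$ contains at least $k^{rc'}$ primes and $(k+1)^r\le2k^r$. We put $x_0=k_0^r$, and work in the Banach space of locally finite complex measures $\nu$ on $(x_0,\infty)$ with
\[
\|\nu\|_1=\int x^{-c_1}\,d|\nu|(x)<\infty .
\]

We first move such a measure onto the primes. For $k\ge k_0$ choose a prime $p_i\in J_{2i}$ for each $1\le i\le r$, and let $\ell_1,\dots,\ell_r$ be the Lagrange polynomials of these nodes. The nodes are at least $|I_k|/2r$ apart, so $|\ell_i|\le(2r)^{r-1}$ on $I_k$. Average the measure
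\[
\sum_{i=1}^r\Big(\int_{I_k}\ell_i\,d\nu\Big)\delta_{p_i}
\]
over all choices of $(p_1,\dots,p_r)$, sum over $k\ge k_0$, and call the result $\cQ\nu$. The map $\cQ$ is linear, and
\be\label{moments}
\int_{I_k}P\,d(\cQ\nu)=\int_{I_k}P\,d\nu
\ee
for every polynomial $P$ of degree less than $r$. We have $|\cQ\nu|(I_k)\ll|\nu|(I_k)$. Also, because of the averaging, a prime of $I_k$ receives mass $O(k^{-rc'}|\nu|(I_k))$. Thus there is a $C\ge1$ such that
\be\label{Q bounds}
\|\cQ\nu\|_1\le C\|\nu\|_1,\qquad |\cQ\nu(\{p\})|\le C\|\nu\|_1 .
\ee

Now let $\alpha=\sum_{p>x_0}a(p)\delta_p$. Put $a(p)=0$ for $p\le x_0$, extend $a$ to a completely multiplicative function, and let
\[
\mathcal N(\alpha)=\sum_{n\ \text{composite}}a(n)\delta_n .
\]
Suppose that $\|\alpha_1\|_1,\|\alpha_2\|_1\le\xi=1/(8C)$. Grouping the integers $n$ by their number $j$ of prime factors, and changing one factor at a time, we find that
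\be\label{N Lip}
\|\mathcal N(\alpha_1)-\mathcal N(\alpha_2)\|_1\le\sum_{j\ge2}j\xi^{j-1}\|\alpha_1-\alpha_2\|_1\le\frac1{2C}\|\alpha_1-\alpha_2\|_1 .
\ee
Let $\mu_G$ be the measure $g(x)\,dx$ on $(x_0,\infty)$. By \eqref{g}, $\|\mu_G\|_1\le\|G\|/(c_1-c)$. So if $\epsilon_0$ is small and $\|G\|\le\epsilon_0$, the map
\[
\alpha\longmapsto\cQ\big(\mu_G-\mathcal N(\alpha)\big)
\]
is a contraction, with constant $\frac12$, of the ball $\|\alpha\|_1\le\xi$ of measures supported on the primes. Let $\alpha_G$ be its fixed point and $F_G$ the corresponding Euler product, which converges absolutely for $\sigma\ge c_1$. Then $\alpha_0=0$ and
\be\label{alpha Lip}
\|\alpha_{G_1}-\alpha_{G_2}\|_1\ll\|G_1-G_2\|.
\ee
The second bound in \eqref{Q bounds} gives $a(p)\ll\|G\|$. After decreasing $\epsilon_0$ we therefore have $|a(p)|\le1$.

Put $\nu_G=\alpha_G+\mathcal N(\alpha_G)-\mu_G$. By \eqref{moments}, $\nu_G$ annihilates the polynomials of degree less than $r$ on each $I_k$. By \eqref{N Lip} and \eqref{alpha Lip}, $\|\nu_{G_1}-\nu_{G_2}\|_1\ll\|G_1-G_2\|$. For $c_1\le\sigma<c'$ we have
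\be\label{R formula}
R_G(s)=1-\int_0^{x_0}g(x)x^{-s}\,dx+\sum_{k\ge k_0}\int_{I_k}x^{-s}\,d\nu_G(x).
\ee
If a measure $\nu$ annihilates these polynomials and $0\le\sigma\le1$, then Taylor's theorem gives
\[
\int_{I_k}x^{-s}\,d\nu(x)\ll\tau^r|I_k|^rk^{-r(\sigma+r)}|\nu|(I_k)\ll\tau^rk^{-r}|\nu|(I_k).
\]
The sum of the right-hand side over $k$ is $O(\tau^r\|\nu\|_1)$. By \eqref{g}, the first integral in \eqref{R formula} is holomorphic for $\sigma<c'$, and is $O(\|G\|)$ for $0\le\sigma\le c_1$. Hence \eqref{R formula} continues $R_G$ to $0<\sigma<c'$. Applying the same bounds to $\nu_{G_1}-\nu_{G_2}$ and to $G_1-G_2$, we obtain \eqref{R Lip} for $\sigma\le c_1$. For $c_1\le\sigma\le c'$ it follows directly from $R_G=F_G-G$, \eqref{N Lip} and \eqref{alpha Lip}.
\end{proof}

We can now prove Proposition~\ref{prop}. Take $r,C_0,\epsilon_0$ from Lemma~\ref{lem primes}, and put
\[
C_1=C_0+1+|w|,\qquad \eta=\frac{\epsilon_0}{4C_1}.
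\]
Take $M$ from Lemma~\ref{lem multiplier} with this $\eta$ and with $N=r+2$. Then let $d$ and $q$ be so large that \eqref{chi small} holds with $L=M+r+2$. None of these choices involves $\cZ$.

Given $\cZ$, let $B$ be the function in Lemma~\ref{lem multiplier}. For $\|G\|\le\epsilon_0$ define
\[
V_G=w+B\,(R_G-w).
\]
This is regular on $1-c'\le\sigma\le c'$, and $V_G-w$ vanishes on $\cZ$. By \eqref{B bounds} and \eqref{R Lip}, on this strip
\[
|R_G-w|\le C_1\tau^r,\qquad |V_G|\le2C_1\tau^{M+r},\qquad |V_{G_1}-V_{G_2}|\le C_1\tau^{M+r}\|G_1-G_2\|.
\]
Both the strip and $\tau$ are invariant under $s\mapsto1-\bar s$, so the last two bounds hold for $V_G^*$ as well. On $c\le\sigma\le c'$ we now set
\[
\Psi(G)=(B-1)(R_G-w)+\chi V_G^* .
\]
From \eqref{B bounds} and \eqref{chi small} we see that $\Psi(G)\in\cB$, that $\|\Psi(G)\|\le3C_1\eta\le\epsilon_0$, and that
\[
\|\Psi(G_1)-\Psi(G_2)\|\le2C_1\eta\|G_1-G_2\|\le\tfrac12\|G_1-G_2\|.
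\]
Therefore $\Psi$ has a fixed point $G$ with $\|G\|\le\epsilon_0$. For this $G$ and for $c_1<\sigma<c'$,
\[
F_G=R_G+G=R_G+(B-1)(R_G-w)+\chi V_G^*=V_G+\chi V_G^* .
\]
By Lemma~\ref{lem reflect}, $F=F_G$ and $V=V_G$ have all the required properties. This proves the proposition, and with it Theorem~\ref{thm 1}.

\section{Proof of Theorem~\ref{thm 2}}

A progression on the critical line has $n_\cZ(k)\le1+1/u$, so part (i) is a special case of Theorem~\ref{thm 1}.

For part (ii), let $\cZ$ consist of the points $\frac12+ik$ with $k=1,2,\dots$, the $k$th having multiplicity $\lfloor\log(k+3)\rfloor$. By Theorem~\ref{thm 1}, some $F\in\cS$ vanishes on $\cZ$. Conrey and Ghosh~\cite{CG} proved that every element of $\cS$ is a product of finitely many primitive ones, say $F=F_1\cdots F_m$. Each $F_j$ is holomorphic on the critical line. So for every $k$, one of the factors vanishes at $\frac12+ik$ to order at least $\lfloor\log(k+3)\rfloor/m$.

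For large $T$, the same factor occurs for at least $T/(3m)$ integers $k\in(T/2,T]$, and at these points its order is at least $(\log T)/(3m)$. There are only $m$ factors, so one of them has this property for arbitrarily large $T$. This proves (ii) with $\kappa=1/(3m)$.

\section{Proof of Theorem~\ref{thm 3}}

We apply Proposition~\ref{prop} with $b=\frac12$, $c=\frac23$, $c'=\frac34$, $A=1$ and $w=a/2$. Fix $d\ge7$ and $q$ as large as the proposition requires. Since these requirements do not involve $\cZ$, we are free to choose $\cZ$ in terms of $\chi$.

By Stirling's formula, $\chi(\frac12+it)=e^{-i\vartheta(t)}$, where $\vartheta$ is real and $\vartheta'(t)=d\log t+O_{d,q}(1)$ for $t\ge1$. Hence the equation
\be\label{Gram}
\chi(\tfrac12+it)=a/\bar a
\ee
has $\frac d{2\pi}\log k+O_{d,q}(1)$ solutions in $[k,k+1)$ when $k$ is large. As $d>2\pi$, we may select $\lfloor\log k\rfloor$ of them for each large $k$. Let $\cZ$ be the set of the corresponding points $\frac12+it$. It satisfies \eqref{density} with $A=1$, and has $(1+o(1))T\log T$ points up to height $T$.

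Let $F$ and $V$ be given by the proposition. At $\rho\in\cZ$ we have $V(\rho)=a/2$, and $V^*(\rho)=\bar a/2$ because $1-\bar\rho=\rho$. By \eqref{shape} and \eqref{Gram},
\[
F(\rho)=\frac a2+\frac a{\bar a}\cdot\frac{\bar a}2=a .
\]
The theorem follows.

\section{Proof of Theorem~\ref{thm 4}}

We keep the shape \eqref{shape}, but must now arrange that $V$ has no zeros to the right of the critical line. For this reason we work with $\log F$ instead of $F$. Set
\[
\delta=\frac{1-\Theta}4\le\frac18,\qquad c=\frac12+\delta,\qquad c'=\frac12+2\delta,
\]
and let $c_1$, $\cB$ and $g$ be as in Section~2. The following takes the place of Lemma~\ref{lem primes}.

\begin{lem}\label{lem log}
Assume Hypothesis $\mathscr H_\Theta$. For $G\in\cB$ with $\|G\|\le\frac12$, let $F_G$ be the Euler product \eqref{Euler} with $a(p)=g(p)\log p$. It converges absolutely for $\sigma>c$, and $R_G=\log F_G-G$ extends to a regular function on $1-c'\le\sigma\le c'$. Moreover $R_0=0$, and there is a $C_0=C_0(\Theta)\ge1$ such that on this strip
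\be\label{log Lip}
|R_{G_1}(s)-R_{G_2}(s)|\le C_0(\log\tau)\,\|G_1-G_2\|.
\ee
\end{lem}

\begin{proof}
By \eqref{g}, $|a(p)|\le\|G\|\,p^{c-1}\log p$. This is at most $\frac12$, since $c\le\frac58$ and $x^{-3/8}\log x<1$. The absolute convergence follows, and so does \eqref{log Lip} for $c_1\le\sigma\le c'$.

For $\sigma\ge1-c'$ we have $|a(p)p^{-s}|\le\|G\|\,p^{-5/8}\log p$. So the part $\sum_p\sum_{j\ge2}a(p)^j/(jp^{js})$ of $\log F_G$ converges uniformly there, and changes by $O(\|G_1-G_2\|)$ when $G_1$ is replaced by $G_2$. It remains to treat $\sum_pa(p)p^{-s}-G(s)$, which is linear in $G$.

Put
\[
D(s)=\sum_p\frac{\log p}{p^s}-\frac1{s-1}.
\]
By Hypothesis $\mathscr H_\Theta$ and the partial fraction formula for $\zeta'/\zeta$ (see~\cite[Theorem~9.6(A)]{T}), $D$ continues holomorphically to $\sigma>\Theta$, and $D(s)\ll\log\tau$ for $\sigma\ge\Theta+\delta$. For $c<\sigma<c'$ the definition of $g$ gives
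\[
\sum_p\frac{a(p)}{p^s}=\frac1{2\pi i}\int_{(c)}G(z)\Big(D(s+1-z)+\frac1{s-z}\Big)\,dz .
\]
In the term containing $1/(s-z)$ we move the line of integration to $\Re z=c'$, past the pole at $z=s$. We obtain
\[
\sum_p\frac{a(p)}{p^s}-G(s)=\frac1{2\pi i}\int_{(c)}G(z)D(s+1-z)\,dz+\frac1{2\pi i}\int_{(c')}\frac{G(z)}{s-z}\,dz .
\]
If $\sigma\ge1-c'$ and $\Re z=c$, then $\Re(s+1-z)\ge1-3\delta=\Theta+\delta$. Hence the right-hand side is holomorphic for $1-c'\le\sigma<c'$, and is $O(\|G\|\log\tau)$ for $1-c'\le\sigma\le c_1$. This completes the proof of \eqref{log Lip}.
\end{proof}

Put $\epsilon_0=1/(2C_0)$ and $\eta=\epsilon_0/(8C_0)$. We may suppose that $A\ge1$. For $\rho=\frac12+i\gamma\in\cZ$ let
\[
\phi_\rho(s)=(|\gamma|+3)^{(s-\rho)^2-K(s-\rho)} .
\]
These functions satisfy \eqref{phi bound} with $b'=\frac12$ and $C=1$. We take $K$ and $M$ from Lemma~\ref{lem product} with $N=2$, so that $B=\prod_{\rho\in\cZ}(1-\phi_\rho)$ vanishes on $\cZ$ and satisfies \eqref{B bounds}. Since $K\ge2$, we also have
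\be\label{phi small}
|\phi_\rho(s)|\le e^{-|s-\rho|^2}\qquad(\tfrac12\le\sigma<1).
\ee
In particular, $B$ has no zeros with $\frac12<\sigma<1$. Finally, let $d$ and $q$ be so large that \eqref{chi small} holds with $L=M+4$.

For $\|G\|\le\epsilon_0$ write $E_G=\exp(R_G^*-R_G)$. By \eqref{log Lip}, on $1-c'\le\sigma\le c'$ we have $|R_G|\le\frac12\log\tau$, and therefore
\[
|E_G|\le\tau,\qquad |E_{G_1}-E_{G_2}|\le2C_0\tau^2\|G_1-G_2\|.
\]
On $c\le\sigma\le c'$ the function $W_G=B-1+\chi B^*E_G$ thus satisfies
\[
|W_G|\le2\eta\tau^{-2}\le\tfrac12,\qquad |W_{G_1}-W_{G_2}|\le2C_0\eta\,\tau^{-2}\|G_1-G_2\|.
\]
The principal branch of $\log(1+z)$ has Lipschitz constant $2$ on $|z|\le\frac12$. Hence $G\mapsto\log(1+W_G)$ maps the ball $\|G\|\le\epsilon_0$ into itself, with Lipschitz constant at most $4C_0\eta\le\frac12$. Let $G$ be its fixed point, and put $F=F_G$ and $V=Be^{R_G}$. For $c<\sigma<c'$,
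\[
F=e^{R_G}(1+W_G)=Be^{R_G}+\chi B^*e^{R_G^*}=V+\chi V^* .
\]
Since $|V|\le\tau^{M+1}$, Lemma~\ref{lem reflect} shows that $F\in\cS(d,q)$ and that \eqref{shape} holds. At each point of the critical line $V$ and $V^*$ vanish to the same order. Consequently $F$ vanishes on $\cZ$.

It remains to locate the other zeros. By the last remark and \eqref{phi small}, the function
\[
\Omega=\frac{\chi V^*}{V}=\frac{\chi B^*E_G}{B}
\]
is holomorphic on $\frac12\le\sigma\le c$. It has modulus $1$ on the line $\sigma=\frac12$, and modulus at most $2\eta<1$ on the line $\sigma=c$.

Each interval $[k,k+1)$ contains a number $T_k$ at distance at least $1/(2A+2)$ from all the ordinates of $\cZ$. On the segment $t=T_k$, $\frac12\le\sigma\le c$, we see from \eqref{phi small} that
\[
|B(s)|\ge\prod_{\rho\in\cZ}\big(1-e^{-(T_k-\gamma)^2}\big)\gg_A1 .
\]
So $\Omega$ is bounded on these segments by a fixed power of $\tau$. Apply the maximum principle to $\Omega(s)e^{\epsilon s^2}$ on the rectangle $\frac12\le\sigma\le c$, $T_{-k}\le t\le T_k$. Letting $k\to\infty$ and then $\epsilon\to0^+$, we find that $|\Omega|\le1$ throughout the strip. As $\Omega$ is not constant, $|\Omega|<1$ for $\frac12<\sigma\le c$.

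It follows that $F=V(1+\Omega)$ has no zeros with $\frac12<\sigma\le c$. It has none with $\sigma>c$, where its Euler product converges absolutely. Thus $\Phi=HF$ does not vanish for $\sigma>\frac12$, and by the functional equation all its zeros lie on the critical line. This proves Theorem~\ref{thm 4}.

\end{document}
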